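\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Dom}{\operatorname{Dom}}

\begin{document}

\title{The Ten Martini Problem for analytic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of a one-frequency Schr\"odinger operator with any
non-constant real analytic potential is a Cantor set for all but countably many
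frequencies, and that the set of exceptions can be infinite.
\end{abstract}

\maketitle

\section{Introduction}

A real analytic function $v:\T=\R/\Z\to\R$ (the {\it potential}), a {\it
frequency} $\alpha$ and a {\it phase} $x$ define an operator on $\ell^2(\Z)$,
\begin{equation}\label{op}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n.
\end{equation}
For irrational $\alpha$ its spectrum $\Sigma_{v,\alpha}$ is independent of $x$
and has no isolated points. It is therefore a Cantor set unless it contains an
interval. Avila and Jitomirskaya \cite{AJ}, following \cite{CEY}, \cite{P1},
\cite{AK} and others, solved the Ten Martini Problem: there is no interval when
$v=2\lambda\cos2\pi x$, $\lambda\ne0$, whatever the irrational $\alpha$. For
this potential all gaps are now known to be open \cite{AYZ}, \cite{BF}.

For other potentials, what is known depends on the Lyapunov exponent. Where it
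is positive, intervals were excluded by Goldstein and Schlag \cite{GS} for
almost every frequency, and recently by Ge, Jitomirskaya and You \cite{GJY2} for
every irrational frequency (see also \cite{HSY}). Where it vanishes, the picture
has been much less complete. Cantor spectrum is known for generic small
potentials at a Diophantine frequency \cite{E}, \cite{P2}, and for the Type~I
class of \cite{GJY1}, which contains the perturbations of the cosine. On the
other hand, Argentieri and Avila have announced small analytic potentials with
intervals in the spectrum (see the introduction of \cite{GJY2}). As far as we
know, for a general small potential, even a trigonometric polynomial, Cantor
spectrum was not known for almost every frequency. Our result needs no hypothesis
on the size of the potential, on its type, or on the Lyapunov exponent.

\begin{mainthm}
Let $v$ be real analytic and non-constant. Then $\Sigma_{v,\alpha}$ is a Cantor
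set for all but countably many $\alpha$.
\end{mainthm}

Let $X(v)\subset\T$ be the set of irrational $\alpha$ for which
$\Sigma_{v,\alpha}$ contains an interval. The bound on its cardinality cannot be
improved.

\begin{thm}\label{examples}
There are arbitrarily small non-constant real analytic potentials $v$ such that
$X(v)$ is infinite.
\end{thm}

For trigonometric polynomials we also have an estimate that holds at every
frequency. Let $dN$ be the density of states measure, whose support is
$\Sigma_{v,\alpha}$.

\begin{thm}\label{trig}
If $v$ is a real trigonometric polynomial of degree $d\ge1$ and $\alpha$ is
irrational, then $dN(\inter\Sigma_{v,\alpha})\le1-\frac1d$.
\end{thm}

The case $d=1$ is the theorem of \cite{AJ}.

What is new here concerns zero Lyapunov exponent. For positive exponent we quote
\cite{GJY2}. From \cite{AJ} we take the idea that an interval in the spectrum
would, through Kotani theory, make the $m$-function unreasonably regular. We
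exploit this regularity in the frequency variable, which we make complex. Complex
frequencies are a classical device in small divisor problems, see \cite{MS} and
the references there. We also adapt Watson's uniqueness theorem \cite{W},
Thomas's use of complex quasimomenta \cite{T}, and the harmonic approximation
\cite{Si2}. Theorem \ref{trig} rests on Avila's global theory \cite{A}.

\subsection{Strategy}

Suppose that the Lyapunov exponent vanishes on a fixed interval $J$ for
uncountably many frequencies, and let $\alpha_0$ be a non-isolated one. The
$m$-function is of Gevrey class $2$ in $\alpha$. This class is not
quasianalytic, so information does not spread along the real $\alpha$ axis.
However, all Taylor coefficients of $m$ at $\alpha_0$ extend holomorphically
across $J$. Truncating the Taylor series solves the Riccati equation up to an
error $e^{-c/|\alpha-\alpha_0|}$, for complex $\alpha$ as well (\S\ref{reg}).

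When $\Im\alpha>0$ the Aubry dual of (\ref{op}) has discrete spectrum. The gap
with label $k$ becomes a pair of eigenvalues, and the square of their difference
is holomorphic in $\alpha$. If the gap lies in $J$ at the frequency $\alpha_0$,
this function is $O(e^{-c/|\alpha-\alpha_0|})$ in most of a disk tangent to $\R$
at $\alpha_0$. That rate is just fast enough to make it vanish identically
(\S\ref{cont}). Several rationally independent choices of $\alpha_0$ then give
arbitrarily many consecutive labels whose gaps are closed identically in
$\alpha$.

To see that this is impossible we move $\alpha$ to the imaginary axis, where the
dual operator is again self-adjoint, and let $\alpha\to0$. In this limit the
closed gaps produce an eigenvalue whose multiplicity exceeds the number of minima
of $v$ (\S\ref{imag}). No Diophantine condition on $\alpha_0$ is used.

\begin{rem}
We have not been able to decide whether $X(v)$ is empty for every non-constant
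trigonometric polynomial. The potentials of Theorem \ref{examples} are only
constructed in a strip.
\end{rem}

\section{Background}

Let $\HH$ be the upper half plane and $\T_h=\{x\in\C/\Z:|\Im x|<h\}$. We fix
$h>0$ such that $v$ is holomorphic on $\T_h$ with $v,v'$ bounded, and write
$\|v\|=\max_\T|v|$. The letters $c,C$ denote positive constants which may change
from line to line.

\subsection{Cocycles and Lyapunov exponents}

For irrational $\alpha$ let
\[
A_E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\quad
L_\alpha(E)=\lim_{n\to\infty}\frac1n\int_\T
\ln\|A_E(x+(n-1)\alpha)\cdots A_E(x)\|\,dx.
\]
The Thouless formula \cite{AS} reads $L_\alpha(E)=\int\ln|E-E'|\,dN(E')$.

\begin{thm}[\cite{GJY2}, Theorem 1.1]\label{super}
If $v$ is real analytic and non-constant and $\alpha$ is irrational, then
$\Sigma_{v,\alpha}\cap\{L_\alpha>0\}$ contains no interval.
\end{thm}

As $L_\alpha$ is continuous \cite{BJ}, it follows that $L_\alpha=0$ on
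$\inter\Sigma_{v,\alpha}$. For an open interval $J\subset\R$ we put
\[
S_J=\{\alpha\in\R\setminus\Q:\ L_\alpha=0\text{ on }J\}.
\]

\subsection{Kotani theory}

For $\alpha\in\R$ and $\Im E\ne0$ the Riccati equation
\begin{equation}\label{ric}
m(x+\alpha)+\frac1{m(x)}=E-v(x)
\end{equation}
has a unique solution $m(E,\cdot,\alpha):\T\to\HH$. If $\Im E>0$, it is the
unstable direction of the cocycle, and is given by the continued fraction
\begin{equation}\label{cf}
z_1-1/(z_2-1/(z_3-\cdots)),\qquad z_j=E-v(x-j\alpha).
\end{equation}
If $\Im E<0$, it is the stable direction, and $-1/m$ is the same continued
fraction with $z_j=v(x+(j-1)\alpha)-E$. For irrational $\alpha$ and $E\in\HH$ we
have, with principal logarithms,
\begin{equation}\label{w}
w(E):=\int_\T\log m(E,x,\alpha)\,dx=\int\log(E-E')\,dN(E'),\qquad\Re w=L_\alpha.
\end{equation}

\begin{thm}[\cite{Si1}; compare \cite{AJ}, \S2.3]\label{kotani}
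If $\alpha\in S_J$, then for almost every $x$ the function
$E\mapsto m(E,x,\alpha)$ on $\C\setminus\R$ extends holomorphically across $J$.
\end{thm}

\subsection{Complex frequencies}\label{dual}

For $\alpha\in\HH$ and $\sigma\in\C$, let $T$ be the normal operator on $L^2(\T)$
that multiplies $e^{2\pi inx}$ by $e^{2\pi i(n+\sigma)\alpha}$. Thus
$T\psi(x)=e^{2\pi i\sigma\alpha}\psi(x+\alpha)$. Set
\[
P_{\alpha,\sigma}=T+T^{-1}+v.
\]
In Fourier coordinates this is the Aubry dual of (\ref{op}). Its domain
$\mathcal D=\Dom T\cap\Dom T^{-1}$ is the Hardy space of $\T_{\Im\alpha}$. The
eigenvalues $2\cos2\pi(n+\sigma)\alpha$ of $T+T^{-1}$ grow exponentially, locally
uniformly in $(\alpha,\sigma)$. Hence $P_{\alpha,\sigma}$ has compact resolvent,
jointly holomorphic in $(E,\alpha,\sigma)$ off the spectrum, and its spectrum
lies within $\|v\|$ of that of $T+T^{-1}$. We count eigenvalues with algebraic
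multiplicity. When a contour encloses exactly two of them, the square of their
difference is holomorphic in $\alpha$.

If $\alpha=it$ with $t>0$, and $\sigma\in\R$, the operator is self-adjoint. Its
eigenvalues $\nu_1(\sigma,t)\le\nu_2(\sigma,t)\le\cdots$ are continuous in
$(\sigma,t)$.

For $\sigma=k/2$ with $k\ge1$ an integer, the eigenvalues of $T+T^{-1}$ are
\[
a_j(\alpha)=2\cos\pi j\alpha,\qquad j\ge0,\quad j\equiv k\bmod2,
\]
and they are double for $j>0$. When $\alpha=it$, the eigenvalue $a_k$ occupies
the positions $k$ and $k+1$.

\begin{definition}
$K(v)$ is the set of $k\ge1$ such that $\nu_k(k/2,t)=\nu_{k+1}(k/2,t)$ for all
sufficiently large $t$.
\end{definition}

\subsection{Multiplicities}\label{mult}

We use the following facts from \cite{GoS}. Let $F(\omega)$ be a holomorphic
family of Fredholm operators between two Hilbert spaces, defined near a closed
disk and invertible on its boundary. Its {\it multiplicity} in the disk is the
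integer $\frac1{2\pi i}\operatorname{tr}\oint F'F^{-1}d\omega$. The multiplicity
is additive under products. It does not change if we add to $F$ a holomorphic
family $R$ of compact operators with $\|RF^{-1}\|<1$ on the boundary. If
$F(\omega)=P_{\alpha,\sigma}-E(\omega)$ with $E(\cdot)$ univalent, it is the
number of eigenvalues in the image of the disk.

\section{Regularity of the $m$-functions in the frequency}\label{reg}

\begin{lemma}\label{gevrey}
Let $s=\min\{1,|\Im E|\}>0$. Put $m^\circ=m-E$ if $\Im E>0$, and $m^\circ=m$ if
$\Im E<0$. Then $m$ is $C^\infty$ in $(x,\alpha)\in\T\times\R$, and there is
$C=C(v)$ such that
\[
|\partial_x^a\partial_\alpha^bm^\circ|\le(C/s)^{C(a+b+1)}\,a!\,(b!)^2,
\qquad a,b\ge0.
\]
\end{lemma}

\begin{proof}
Let $\Im E>0$, and let $m_n$ be (\ref{cf}) truncated after $z_n$. If $c=c(v)$ is
small, then $\Im z_j\ge s/2$ for $j\le n+1$ on the complex domain
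$|\Im x|+(n+1)|\Im\alpha|<cs$.

For $\Im z\ge s/2$, the map $\zeta\mapsto z-1/\zeta$ preserves the hyperbolically
convex set $\{\Im\zeta\ge s/2\}$. There it contracts the hyperbolic metric of
$\HH$ by the factor
\[
\frac{\Im\zeta/|\zeta|^2}{\Im z+\Im\zeta/|\zeta|^2}\le\frac1{1+s^2/4}.
\]
The points $z_n$ and $z_n-1/z_{n+1}$ are at hyperbolic distance at most $4/s^2$.
Moreover $\zeta\mapsto1/\zeta$ is $2/s$-Lipschitz on this set, from the
hyperbolic to the Euclidean metric. It follows that
$|m_{n+1}-m_n|\le Cs^{-3}e^{-s^2n/8}$ on the above domain. By Cauchy's estimates,
for real $x$ and $\alpha$,
\[
|\partial_x^a\partial_\alpha^b(m_{n+1}-m_n)|\le
a!\,b!\,(C/s)^{a+b+3}(n+1)^be^{-s^2n/8}.
\]
Now sum over $n$, using $\sum_n(n+1)^be^{-s^2n/8}\le b!\,(C/s^2)^{b+1}$. If
$\Im E<0$, apply the same argument to the negative reciprocals of the truncated
fractions.
\end{proof}

\begin{thm}\label{taylor}
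Let $\alpha_0$ be a non-isolated point of $S_J$ and let $E_0\in J$. There is a
disk $\Delta$ centered at $E_0$, with $\Delta\cap\R\subset J$, such that the
following holds. For every $\eta>0$ there are $\delta\in(0,h)$ and $c,C,C_0>0$
such that the functions
\[
\mu_b(E,x)=\frac1{b!}\,\partial_\alpha^bm(E,x,\alpha_0)
\]
extend holomorphically to $U\times\T_\delta$, where
$U=\Delta\cup\{\Im E>\eta\}$, and satisfy there
\[
|\mu_0-E|\le C,\qquad\Im\mu_0\ge c,\qquad|\mu_b|\le C_0^b\,b!\quad(b\ge1).
\]
The assertions about $\mu_0$ hold for every $\alpha_0\in S_J$.
\end{thm}

\begin{proof}
Choose $r\le1$ with $[E_0-r,E_0+r]\subset J$, and let $p(E)=(E-E_0)^2-r^2$. On
the circle $|E-E_0|=r$ we have $|p(E)|=2r|\Im E|$. Fix a non-real $E$ inside this
circle. By Theorem \ref{kotani}, for $\alpha\in S_J$ and almost every $x$,
\begin{equation}\label{cauchy}
m(E,x,\alpha)=\frac1{2\pi i\,p(E)^n}\oint_{|E'-E_0|=r}
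\frac{p(E')^n\,m(E',x,\alpha)}{E'-E}\,dE'.
\end{equation}
Given $a$ and $b$, take $n=\lceil C(a+b+1)\rceil$ with $C$ from Lemma
\ref{gevrey}. Both sides of (\ref{cauchy}) are then of class $C^{a+b}$ on
$\T\times\R$, so they agree on $\T\times S_J$. By Rolle's theorem their
derivatives $\partial_x^a\partial_\alpha^b$ agree at $\alpha=\alpha_0$. Only here,
and only for $b\ge1$, do we use that $\alpha_0$ is not isolated.

The derivative of the right side is holomorphic in $E$, and is at most
$C^{a+b+1}a!\,(b!)^2$ for $|E-E_0|<r/2$. Lemma \ref{gevrey} gives the same bound
for the derivatives of $m-E$ on $\{\Im E>\eta\}$. Summing the Taylor series in $x$
gives the extensions and the upper bounds.

Let $\Delta$ have radius $r/4$. For real $x$ the harmonic function $\Im\mu_0$ is
positive at non-real $E$, hence on all of $\{|E-E_0|<r/2\}$. Also
$\Im\mu_0\ge\Im E$ on $\HH$. Thus $\Im\mu_0$ is bounded below on $U\times\T$, and
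so on $U\times\T_\delta$ once $\delta$ is small.
\end{proof}

From now on we write $\eps=\alpha-\alpha_0$. An integer $n$ is {\it admissible}
for $\eps\in\C$ if $\frac1{12}<C_0n|\eps|<\frac16$. For such $n$ put
\[
M=\sum_{b<n}\mu_b\eps^b,\qquad
R(E,x)=M(E,x+\alpha)+\frac1{M(E,x)}-E+v(x).
\]

\begin{cor}\label{approx}
There is $c_0>0$ such that the following holds for all small complex $\eps\ne0$,
uniformly in $E\in U$ and in the admissible $n$. On $\T_\delta$ we have
$|M-\mu_0|\le C|\eps|$. On $\T$ we have $|R|\le e^{-c_0/|\eps|}$. Two admissible
choices of $n$ give functions $M$ that differ by at most $e^{-c_0/|\eps|}$.
\end{cor}

\begin{proof}
Fix a large $n$ and let $\eps$ vary in the disk $|\eps|\le1/(2C_0n)$. As
$b!\le n^{b-1}$ for $1\le b<n$, we get $|M-\mu_0|\le2C_0|\eps|$. Hence $R$ is
holomorphic in $\eps$ and uniformly bounded on this disk. By (\ref{ric}) it
vanishes to order $n$ at $\eps=0$, first for non-real $E$ and then for all
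$E\in U$ by continuity. The Schwarz lemma gives $|R|\le C(2C_0n|\eps|)^n$, which
is at most $C3^{-n}$ if $n$ is admissible. If $n<n'$ are both admissible, the two
sums differ by at most $\sum_{b\ge n}6^{-b}$.
\end{proof}

\section{Analytic continuation in the frequency}\label{cont}

\begin{thm}\label{collapse}
Let $\alpha_0$ be a non-isolated point of $S_J$. There is a non-empty open
interval $I\subset\R/2\Z$ such that $K(v)$ contains every sufficiently large $k$
with $k\alpha_0\in I$.
\end{thm}

The proof takes up this section. Constants do not depend on $k$ unless we say so.

\subsection{A spectral parameter}

Fix $E_0$ and $\Delta$ as in Theorem \ref{taylor}. The function
$w=\int_\T\log\mu_0\,dx$ is holomorphic on $\Delta\cup\HH$. By (\ref{w}), its real
part is positive on $\HH$ and vanishes on $\Delta\cap\R$. Write
$w(E_0)=i\theta_0$, and for $\rho>0$ define the half strips
\[
\Pi_j=\{z:\ \Re z>-j\rho,\ |\Im z-\theta_0|<j\rho\}.
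\]

\begin{lemma}
There are $\rho,\eta>0$ and a holomorphic map $z\mapsto E(z)$ from $\Pi_4$ to
$U=\Delta\cup\{\Im E>\eta\}$ such that $w(E(z))=z$.
\end{lemma}

\begin{proof}
The sign of $\Re w$ forces $w'(E_0)\ne0$. So for small $\rho$ there is a local
inverse near the square $|\Re z|,|\Im z-\theta_0|\le4\rho$, with values in
$\Delta$, which sends the part $\Re z>0$ into $\HH$. By (\ref{w}) we have
$\Im w'<0$ on $\HH$, so $w$ is injective there. The vector field $1/w'$ has
positive imaginary part and at most linear growth on each set
$\{\Im E\ge\eta\}$. Its flow therefore exists for all positive times and
increases $\Im E$. It acts on $w$ by real translations. Flowing from the right
side of the square extends the inverse to $\Pi_4$.
\end{proof}

We use Theorem \ref{taylor} and Corollary \ref{approx} with this $\eta$. For
small $\eps$ and admissible $n$ let
\[
W(z)=\int_\T\log M(E(z),x)\,dx.
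\]
Then $|W(z)-z|\le C|\eps|$ on $\Pi_4$, so $W$ is univalent on $\Pi_3$ and
$W(\Pi_3)\supset\Pi_2$. We may thus use $\omega=W(z)\in\Pi_2$ as a coordinate for
the energy. Since $M=E+O(1)$, we also have
\begin{equation}\label{expW}
e^{W(z)}=E(z)+O(1).
\end{equation}

Let $I$ be the image in $\R/2\Z$ of $\{\xi:|\pi\xi+\theta_0|<\rho/2\}$. If
$k\alpha_0\in I$, choose $l\in\Z$ with $|\pi(2l-k\alpha_0)-\theta_0|<\rho/2$ and
put
\[
\omega_*=\pi i(2l-k\alpha).
\]
Then $\omega_*\in\Pi_1$ whenever $\Im\eps>0$ and $\pi k|\Re\eps|<\rho/2$.

\subsection{Small divisors}

We need a region tangent to $\R$ at $\alpha_0$ that avoids the rationals. Let
$\eta_q=\gamma e^{-\delta q}$. For $\alpha\in\HH$ set
\[
\chi(\alpha)=\frac{\Im\alpha}{|\alpha-\alpha_0|^2}
-\sum_{p/q}\eta_q^2\,\frac{\Im\alpha}{|\alpha-p/q|^2}.
\]
The sum runs over reduced fractions with $|p/q-\alpha_0|<2$, and $\gamma>0$ is
so small that $\sum_{p/q}\eta_q^2\le\frac12$. The function $\chi$ is harmonic and
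\begin{equation}\label{chi}
\chi(\alpha)\le\frac{\Im\eps}{|\eps|^2}\le\frac1{|\eps|},\qquad
\chi(\alpha_0+i\tau)\ge\frac1{2\tau}\quad(\tau>0).
\end{equation}
On $\Omega=\{\chi>1\}$ we have $\Im\eps>|\eps|^2$, and
$|\alpha-p/q|>\eta_q|\eps|$ for each fraction in the sum.

\begin{lemma}\label{gauge}
Let $\alpha\in\Omega$ be close to $\alpha_0$. There is a function $u$,
holomorphic in $(\omega,x)\in\Pi_2\times\T_{\delta/2}$, such that
$M(x)=e^\omega u(x)/u(x-\alpha)$. It satisfies $|\log u|=o(1/|\eps|)$ uniformly as
$\alpha\to\alpha_0$ in $\Omega$.
\end{lemma}

\begin{proof}
Since $M-E$ is bounded and $\Im M\ge c$, the Fourier coefficients of $\log M$
satisfy $|f_j|\le Ce^{-2\pi\delta|j|}$ for $j\ne0$. Put
\[
\log u=\sum_{j\ne0}\frac{f_j\,e^{2\pi ijx}}{1-e^{-2\pi ij\alpha}}.
\]
We have $|1-e^{-2\pi ij\alpha}|\ge c\min\{1,\dist(j\alpha,\Z)\}\ge
c\,\eta_{|j|}|\eps|$. So on $\T_{\delta/2}$ the $j$-th term is at most
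$Ce^{-\delta|j|}/|\eps|$. For fixed $j$ it stays bounded as $\alpha\to\alpha_0$,
because $\alpha_0$ is irrational. The claim follows by dominated convergence.
\end{proof}

\subsection{Pairs of eigenvalues}

For $k\alpha_0\in I$ and a small $\eps_0>0$ let
\[
\Omega_k=\{\alpha\in\Omega:\ |\eps|<\eps_0,\ \pi k|\Re\eps|<\rho/2\},\qquad
\kappa=e^{-c_0/(4|\eps|)}.
\]

\begin{lemma}\label{pair}
If $\eps_0$ is small and $\alpha\in\Omega_k$, then $P_{\alpha,k/2}$ has exactly
two eigenvalues $E_1,E_2$ whose coordinate satisfies
$|\omega-\omega_*|\le\Im\eps$. Both satisfy $|\omega-\omega_*|<\kappa$. They do
not depend on the admissible $n$, and $G=(E_1-E_2)^2$ is holomorphic on
$\Omega_k$.
\end{lemma}

\begin{proof}
Write $f^+=f(\cdot+\alpha)$. Using $Tf=f^+T$ and the definition of $R$, we get
$P_{\alpha,k/2}-E=F+R$, where
\begin{equation}\label{factor}
F=(1-M^{-1}T^{-1})(T-M^+)
=u^{-1}\,(1-e^{-\omega}T^{-1})\,uu^+\,(T-e^\omega)\,u^{-1}.
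\end{equation}
Here $T-e^\omega:\mathcal D\to\Dom T^{-1}$ and
$1-e^{-\omega}T^{-1}:\Dom T^{-1}\to L^2$ are diagonal Fredholm operators for the
graph norms. The multiplication operators in (\ref{factor}) are isomorphisms of
the respective spaces, since $\Im\alpha$ is much smaller than $\delta$. The
operator $R:\mathcal D\to L^2$ is compact.

Both $1-e^{-\omega}T$ and $1-e^{-\omega}T^{-1}$ have the eigenvalues
\[
1-e^{\omega_*-\omega+2\pi ij\alpha},\qquad j\in\Z.
\]
Let $|\omega-\omega_*|\le\Im\eps$. For $j\ne0$ these numbers have modulus at least
$c\,\Im\eps$, as one sees from the real part of the exponent. For $j=0$ there is
a simple zero at $\omega_*$. Thus $F$ has multiplicity $2$ in this disk, and by
Lemma \ref{gauge},
\[
\|F^{-1}\|_{L^2\to L^2}\le e^{o(1/|\eps|)}\,|\omega-\omega_*|^{-2}.
\]
Corollary \ref{approx} now gives $\|RF^{-1}\|<1$ for
$\kappa\le|\omega-\omega_*|\le\Im\eps$. Note that $\kappa$ is much smaller than
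$|\eps|^2<\Im\eps$. The first two assertions follow from \S\ref{mult}.

A change of admissible $n$ changes $W$ by $O(e^{-c_0/|\eps|})$, so it selects the
same pair. Finally, a given $n$ remains admissible when $\alpha$ varies slightly,
and a fixed contour continues to enclose the pair and no other eigenvalue. Hence
$G$ is holomorphic.
\end{proof}

\begin{lemma}\label{watson}
$G(\alpha_0+i\tau)=0$ for $0<\tau<\eps_0$.
\end{lemma}

\begin{proof}
Let $D=\{\chi>B\}$, where $B>1$ is large depending on $k$. By (\ref{chi}), $D$ is
contained in $\Omega_k$, contains a segment $\{\alpha_0+i\tau:0<\tau<1/(2B)\}$,
and its closure meets $\R$ only at $\alpha_0$. On $D$ the point $\omega_*$ stays
bounded, so Lemma \ref{pair} gives $|G|\le C\kappa^2\le e^{-c_1/|\eps|}$, with
$c_1=c_0/4$.

Put $\zeta=i/\eps$, so that $B<\chi\le\Re\zeta$ on $D$. For $\lambda>0$ consider
the subharmonic function
\[
\varphi_\lambda=\ln|G|+\lambda(\chi-B)-\frac{2c_1}\pi\Re(\zeta\log\zeta).
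\]
Since $\Re(\zeta\log\zeta)\ge\Re\zeta\ln|\zeta|-\frac\pi2|\zeta|$, we have
\[
\varphi_\lambda\le\lambda(\chi-B)-\frac{2c_1}\pi\Re\zeta\,\ln|\zeta|.
\]
So $\varphi_\lambda$ is bounded above, and its upper limit is at most $0$ at
every point of $\partial D$ other than $\alpha_0$. By the Phragm\'en--Lindel\"of
principle, $\varphi_\lambda\le0$ on $D$. Letting $\lambda\to\infty$ gives $G=0$ on
$D$. The segment $\{\alpha_0+i\tau:0<\tau<\eps_0\}$ lies in one component of
$\Omega_k$, and this component meets $D$.
\end{proof}

\subsection{Proof of Theorem \ref{collapse}}

Let $t_k=k^{-1}\ln k$. If $\Im\alpha>t_k$, and $j\ge0$ has the parity of $k$ with
$j\ne k$, then
\[
|a_j(\alpha)-a_k(\alpha)|
=4\Big|\sin\frac{\pi(j+k)\alpha}2\,\sin\frac{\pi(j-k)\alpha}2\Big|
\ge4\sinh\frac{\pi kt_k}2\,\sinh\pi t_k.
\]
The right side tends to infinity with $k$. So for large $k$ the operator
$P_{\alpha,k/2}$ has exactly two eigenvalues within $\|v\|$ of $a_k(\alpha)$,
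while the distance from $a_k(\alpha)$ to all the others tends to infinity,
uniformly in $\alpha$. The square $G_k$ of the difference of these two
eigenvalues is holomorphic on the half plane $\Im\alpha>t_k$. At $\alpha=it$ they
are $\nu_k(k/2,t)$ and $\nu_{k+1}(k/2,t)$, by the min-max principle.

Now let $k$ be large with $k\alpha_0\in I$, and let $\alpha=\alpha_0+i\tau$ with
$t_k<\tau<2t_k$. Then $\alpha\in\Omega_k$, $1\le|e^{\omega_*}|\le k^{2\pi}$, and
$\kappa\le e^{-ck/\ln k}$. As $a_k(\alpha)=e^{\omega_*}+e^{-\omega_*}$, Lemma
\ref{pair} and (\ref{expW}) show that $E_1$ and $E_2$ are within a bounded
distance of $a_k(\alpha)$. They are therefore the pair just described. By Lemma
\ref{watson}, $G_k$ vanishes on a segment, and hence identically. Thus
$k\in K(v)$. \qed

\section{Gaps for imaginary frequencies}\label{imag}

\begin{thm}\label{runs}
If $v$ is non-constant, there is $\ell=\ell(v)$ such that $K(v)$ does not contain
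$\ell$ consecutive integers.
\end{thm}

In this section $\alpha=it$ with $t>0$. The eigenvalues $\nu_j$ may cross as $t$
decreases, and we first control these crossings.

\begin{lemma}\label{flat}
There is $\ell_0=\ell_0(v)$ with the following property. If $E$ is an eigenvalue
of $P_{it,\sigma_0}$ of multiplicity $d\ge3$ for some $\sigma_0\in\R$, then it has
multiplicity $d$ for every $\sigma\in\R$, and $d\le\ell_0$.
\end{lemma}

\begin{proof}
For $\sigma\in\C$ let $V_\sigma=e^{2\pi i\sigma x}\ker(P_{it,\sigma}-E)$. If an
eigenfunction lies in the Hardy space of $\T_y$ with $y<h$, the eigenvalue
equation puts it in that of $\T_{y+t}$. So $V_\sigma$ consists of the holomorphic
functions on $|\Im x|<t+h$ satisfying
\[
\psi(x+1)=e^{2\pi i\sigma}\psi(x),\qquad
\psi(x+\alpha)+\psi(x-\alpha)+v(x)\psi(x)=E\psi(x)\quad(|\Im x|<h).
\]
The vector $\Psi(x)=(\psi(x),\psi(x-\alpha))$ is holomorphic for $-h<\Im x<t+h$,
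and $\Psi(x+\alpha)=A_E(x)\Psi(x)$ for $|\Im x|<h$.

Since $d\ge3$, there is $\psi\ne0$ in $V_{\sigma_0}$ with $\Psi(0)=0$. The zeros
of $\Psi$ then define a divisor $Z$ of positive degree on the torus
$\C/(\Z+\alpha\Z)$. Let $\psi_1\in V_\sigma$. The Wronskian $\det(\Psi_1,\Psi)$
extends to an entire $\alpha$-periodic function, which is multiplied by a
constant under $x\mapsto x+1$. It has a zero, so by the argument principle it
vanishes identically. Hence $\psi_1=f\psi$, where $f$ is meromorphic with poles
bounded by $Z$, and
\[
f(x+\alpha)=f(x),\qquad f(x+1)=e^{2\pi i(\sigma-\sigma_0)}f(x).
\]
Conversely, $f\psi\in V_\sigma$ for each such $f$. By the Riemann--Roch theorem,
$\dim V_\sigma=\deg Z=d$ for all $\sigma\in\C$.

For real $\sigma$ we have $P_{it,\sigma}\ge2+\min v$. For $\sigma=i/(2t)$ the
eigenvalues of $T+T^{-1}$ are $-2\cosh2\pi nt$, so $P_{it,\sigma}$ is
self-adjoint and at most $\max v-2$. Therefore $|E|\le\|v\|$.

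If $t\ge h/8$, the min-max principle gives
$d\le\#\{n:2\cosh2\pi nt\le2\|v\|\}\le C$. If $t<h/8$, consider the convex
function
\[
g(y)=\int_0^1\ln\|\Psi(x+iy)\|\,dx.
\]
The cocycle relation gives $|g(y+t)-g(y)|\le C$ for $|y|<h$, and so $|g'|\le C/t$
on $(-h/2,h/2)$. But $\Psi$ has at least $dh/(2t)$ zeros in $\T_{h/2}$, counted
with multiplicity, and each one increases $g'$ by $2\pi$. Hence $d\le C$.
\end{proof}

\begin{lemma}\label{persist}
Suppose $K(v)$ contains $k_0,\dots,k_0+\ell-1$, where $\ell\ge\ell_0$. Then
\begin{equation}\label{closed}
\nu_k(k/2,t)=\nu_{k+1}(k/2,t),\qquad k_0\le k<k_0+\ell,
\end{equation}
for all $t>0$.
\end{lemma}

\begin{proof}
Let $(t_*,\infty)$ be the largest such interval on which (\ref{closed}) holds, and
suppose $t_*>0$. By continuity, (\ref{closed}) holds at $t_*$. If all these
eigenvalues were exactly double at $t_*$, the squared differences would be
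analytic near $t_*$, and (\ref{closed}) would persist below $t_*$. So one of them,
say $E$, has multiplicity at least $3$.

By Lemma \ref{flat}, the set $\{j:\nu_j(\sigma,t_*)=E\}$ has the same cardinality
$d\le\ell_0$ for all real $\sigma$. By continuity of the $\nu_j$, the set itself
is then independent of $\sigma$. It contains one of $k_0,\dots,k_0+\ell$, so by
(\ref{closed}) it contains all of them. This contradicts $d\le\ell_0\le\ell$.
\end{proof}

Subtracting a constant, assume $\min v=0$. Let $2p$ be the largest order of a
zero of $v$ in $\T$. Let $x_1,\dots,x_r$ be the zeros of this order, with
$v(x)\sim c_j(x-x_j)^{2p}$ near $x_j$. Denote by $e_1\le e_2\le\cdots$ the
eigenvalues of
\[
\bigoplus_{j=1}^r\Big(-\frac{d^2}{dy^2}+c_jy^{2p}\Big)
\quad\text{on}\quad L^2(\R)^r,
\]
and by $\mathcal Q$ the quadratic form of this operator.

\begin{lemma}\label{harmonic}
Let $\xi=t^{1/(p+1)}$. For every $k\ge1$ and $\sigma\in\R$ we have
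$\xi^{-2p}(\nu_k(\sigma,t)-2)\to e_k$ as $t\to0$.
\end{lemma}

\begin{proof}
On functions with $\psi(x+1)=e^{2\pi i\sigma}\psi(x)$ our operator is
$P=2\cosh tD+v$, where $D=-i\,d/dx$. Note that $t^2\xi^{-2}=\xi^{2p}$.

Let $f=(f_1,\dots,f_r)$ have Fourier transform in $C_c^\infty$, and put
\[
\psi(x)=\xi^{-1/2}\sum_{j=1}^r\sum_{n\in\Z}e^{2\pi i\sigma n}
f_j\Big(\frac{x-n-x_j}\xi\Big).
\]
The frequencies of $\psi$ are $O(1/\xi)$, and on them
$2\cosh tD-2=(1+o(1))t^2D^2$. Hence $\|\psi\|\to\|f\|$ and
$\xi^{-2p}\langle(P-2)\psi,\psi\rangle\to\mathcal Q(f)$. Such $f$ form a core for
$\mathcal Q$, so the min-max principle shows that the upper limit is at most
$e_k$.

Conversely, let $\psi$ be a unit vector in the span of the first $k$
eigenfunctions. Since $2\cosh s-2\ge s^2$,
\begin{equation}\label{energy}
\xi^{-2p}\int_0^1\big(t^2|\psi'|^2+v|\psi|^2\big)\,dx
\le\xi^{-2p}(\nu_k(\sigma,t)-2)\le C.
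\end{equation}
In particular $\|\psi'\|\le C/\xi$, and so $\sup|\psi|^2\le C/\xi$. For any $B>0$,
the set $\{v\le B\xi^{2p}\}$ carries all but $C/B$ of the mass of $|\psi|^2$. This
set consists of intervals of length $O_B(\xi)$ around the $x_j$, and of intervals
of length $o(\xi)$ around the other zeros of $v$. The latter carry mass $o(1)$.

Take a sequence $t\to0$ that realizes the lower limit. Along a subsequence, the
rescalings $(\xi^{1/2}\psi(x_j+\xi y))_{j}$ of the first $k$ orthonormal
eigenfunctions converge locally uniformly and weakly in $H^1_{\rm loc}$. No mass
is lost, so the limits are orthonormal. By (\ref{energy}) and lower
semicontinuity, $\mathcal Q$ is bounded by the lower limit on the unit sphere of
their span. The lower limit is thus at least $e_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runs}]
Take $\ell=\max\{\ell_0,r\}$. If $K(v)$ contained $k_0,\dots,k_0+\ell-1$, Lemmas
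\ref{persist} and \ref{harmonic} would give $e_{k_0}=\dots=e_{k_0+\ell}$. But each
of the $r$ summands has simple spectrum, so no eigenvalue has multiplicity
greater than $r$.
\end{proof}

\section{Proof of the Main Theorem}

The following statement does not depend on Theorem \ref{super}.

\begin{thm}\label{zero}
If $v$ is real analytic and non-constant, then $S_J$ is countable for every open
interval $J$.
\end{thm}

\begin{proof}
Otherwise $S_J$ has uncountably many non-isolated points. Let $\ell$ be as in
Theorem \ref{runs}, and choose such points $\alpha_1,\dots,\alpha_\ell$ with
$1,\alpha_1,\dots,\alpha_\ell$ linearly independent over $\Q$. Let
$I_1,\dots,I_\ell\subset\R/2\Z$ be the intervals given by Theorem \ref{collapse}.
By Kronecker's theorem there are arbitrarily large $k$ with
$(k+j)\alpha_j\in I_j$ for $j=1,\dots,\ell$. Then $k+1,\dots,k+\ell\in K(v)$,
which contradicts Theorem \ref{runs}.
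\end{proof}

If $\alpha\in X(v)$, then by Theorem \ref{super} we have $\alpha\in S_J$ for some
interval $J$ with rational endpoints. So $X(v)$ is countable, and the Main Theorem
is proved.

\section{Proof of Theorem \ref{trig}}

Fix $\alpha$, and let $L(E,y)$ be the Lyapunov exponent of $A_E(\cdot+iy)$. The
function $(E,x)\mapsto L(E,\Im x)$ is plurisubharmonic, and
$L(E,y)\ge2\pi dy-C$ by Herman's estimate \cite{H}. We use two results of
\cite{A}. First, $L(E,\cdot)$ is convex and piecewise affine, with slopes in
$2\pi\Z$. Second, on an open interval where it is positive and affine, the cocycle
is uniformly hyperbolic, with invariant directions holomorphic in $x$.

By Kiselman's minimum principle \cite{K}, the function
\[
\Phi(E)=\inf_{y>0}\big(L(E,y)-2\pi y\big)
\]
is subharmonic on $\C$. For large $|E|$, the choice $2\pi dy=\ln|E|$ gives
$\Phi(E)\le(1-\frac1d)\ln|E|+C$. Hence the Riesz measure of $\Phi$ has mass at
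most $1-\frac1d$. It suffices to show that this measure dominates $dN$ on
$\inter\Sigma_{v,\alpha}$.

Let $E\notin\R$. Then $m(E,\cdot,\alpha)$ maps a strip around $\T$ into $\HH$, so
$L(E,\cdot)$ is a positive constant near $0$. Let $[0,y(E)]$ be the largest such
interval on which it is constant. Beyond $y(E)$ the slope is at least $2\pi$, and
therefore
\begin{equation}\label{Phi}
\Phi(E)=L_\alpha(E)-2\pi y(E).
\end{equation}

Let $E_0\in\inter\Sigma_{v,\alpha}$, so that $L_\alpha=0$ on a real neighborhood
of $E_0$. By Theorem \ref{taylor}, $m$ extends to a holomorphic map
$\Delta\times\T_\delta\to\HH$. The function
$m^*(E,x)=\overline{m(\bar E,\bar x)}$ also solves (\ref{ric}), and takes values
in $-\HH$. Let $Q(E,x)$ be the projection of $\C^2$ onto $(m,1)$ along $(m^*,1)$.
It is holomorphic on $\Delta\times\T_\delta$. In terms of its Fourier coefficients
in $x$, put
\[
a(E)=\limsup_{n\to+\infty}\frac1n\ln\|\hat Q_{-n}(E)\|.
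\]

We claim that $a(E)=-2\pi y(E)$ for $E\in\Delta\setminus\R$. By uniform
hyperbolicity, $Q(E,\cdot)$ extends holomorphically to $0\le\Im x<y(E)$.
Conversely, on any strip to which it extends, it is an invariant projection of
rank one. The cocycle is then holomorphically conjugate on this strip to a
diagonal one. So $L(E,\cdot)$ is the absolute value of an affine function there,
and being constant near $0$, it is constant. This proves the claim.

The function $a$ is the upper limit of subharmonic functions that are locally
uniformly bounded above. It thus agrees almost everywhere with a subharmonic
function on $\Delta$. By (\ref{Phi}), so does $\Phi-L_\alpha$. The Riesz measure
of $L_\alpha$ is $dN$, and the theorem follows. \qed

\section{Proof of Theorem \ref{examples}}

We close the gaps in one small interval for each of infinitely many frequencies.
This is done by a Newton scheme of KAM type (compare \cite{E}) in which the
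potential is one of the unknowns. Different frequencies will use different
Fourier coefficients of the potential. Let $\gamma=1/20$.

\begin{lemma}\label{bohr}
There are distinct $\alpha_j\in\T$, and numbers $\theta_j\in[\frac14,\frac34]$ and
$r_j\in(0,\frac1{300})$, $j\ge1$, such that
\begin{equation}\label{dc}
\|k\alpha_j\|_\T\ge\gamma k^{-2}\quad(k\ne0),\qquad
\|k\alpha_j+\theta_j\|_\T\ge\gamma(1+|k|)^{-2}\quad(k\in\Z),
\end{equation}
and such that the sets $B_j=\{k\in\Z:\|k\alpha_j+\theta_j\|_\T\le3r_j\}$ and
$-B_j$, $j\ge1$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Choose a sequence $\beta_n\in\T$ with $2\beta_{n+1}=\beta_n$ at random, according
to Haar measure. Each $\beta_n$ is uniformly distributed, so it satisfies the
first inequality with probability at least $1/2$. By Fatou's lemma, with positive
probability infinitely many terms $\alpha_j=\beta_{n_j}$ satisfy it. Being
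irrational, they are distinct.

If $k\in B_j$, then $k\beta_0$ lies in the closed arc $I_j$ with center
$-2^{n_j}\theta_j$ and radius $3\cdot2^{n_j}r_j$. We make the arcs $\pm I_j$
pairwise disjoint, with total length less than $1/10$, by induction. The second
inequality in (\ref{dc}) excludes a set of $\theta_j$ of measure at most
$5\gamma$. The earlier arcs exclude a set of measure at most $1/10$. Choose
$\theta_j\in[\frac14,\frac34]$ irrational and outside these sets, and then choose
$r_j$ small.
\end{proof}

By (\ref{dc}), no $B_j$ contains $0$ or $\pm1$.

We put $E=2\cos\pi z$ and solve (\ref{ric}) for all $j$ at once. The index $j$ is
mostly omitted, and all estimates are uniform in it. For a family $f=(f_j)$ of
holomorphic functions on $\Delta_j\times\T_s$ we use the Banach algebra norm
\[
\|f\|_{\Delta,s}=\sum_ke^{2\pi s|k|}\,\sup_j\sup_{z\in\Delta_j}|\hat f_{j,k}(z)|.
\]
For a small $\varepsilon_0>0$ set
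\[
\varepsilon_{n+1}=\varepsilon_n^{3/2},\qquad s_n=1+2^{-n},\qquad
N_n=\varepsilon_n^{-1/50},\qquad\rho_n=\varepsilon_n^{1/20}.
\]

We construct real potentials $v_n$, independent of $j$, disks $\Delta_n$ with
center $z_n$ and radius $r+\rho_n$, and holomorphic functions $m_n$ on
$\Delta_n\times\T_{s_n}$. Define $\phi_n(z)$ and $b_n(z,x)$ by
\[
\phi_n=\frac1{\pi i}\int_\T\log m_n\,dx,\qquad
\frac{b_n^+}{b_n}=m_n^2e^{-2\pi i\phi_n},\qquad\int_\T\log b_n\,dx=0,
\]
where again $f^+=f(\cdot+\alpha)$. With norms taken for $(\Delta_n,s_n)$, we
require that the error $F_n=m_n^++1/m_n+v_n-E$ satisfy
$\|F_n\|\le\varepsilon_n$, and that
\begin{equation}\label{ind}
\|m_n-e^{\pi iz}\|\le\tfrac1{10},\quad\|\log b_n\|\le\tfrac1{10},\quad
|\phi_n'-1|\le\tfrac12,\quad\phi_n(z_n)=\theta.
\end{equation}
We start with $m_0=e^{\pi iz}$, $z_0=\theta$ and $v_0=2\lambda\cos2\pi x$, where
$2\lambda e^{4\pi}=\varepsilon_0$.

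Assume that step $n$ is complete. Let $\Delta'$ and $\Delta''$ be the disks about
$z_n$ of radii $r+\rho_n/2$ and $r+\rho_n/4$. Call $k$ {\it resonant} for $j$ if
$|k|\le N_n$ and $\phi_n(\zeta_k)+k\alpha\in\Z$ for some $\zeta_k\in\Delta'$. This
point is unique by (\ref{ind}). For resonant $k$, (\ref{dc}) and (\ref{ind}) give
\[
2\rho_n\le\|k\alpha+\theta\|_\T\le\tfrac32(r+\rho_n/2).
\]
Hence $\rho_n\le\frac65r$, and $k\in B_j$.

We look for a real trigonometric polynomial $f$, independent of $j$, such that
$g=b_n^+(F_n+f)$ satisfies $\hat g_k(\zeta_k)=0$ for every $j$ and every $k$
resonant for $j$. For these $k$ we impose
\[
\hat f_k=-\big(b_n^+F_n+(b_n^+-1)f\big)^{\wedge}_k(\zeta_k),\qquad
\hat f_{-k}=\overline{\hat f_k},
\]
and we set the other coefficients equal to zero. The conditions do not conflict,
because the sets $\pm B_j$ are disjoint. They form a fixed point equation with
contraction constant at most $2\|b_n^+-1\|<\frac12$. So there is a solution, and
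$\|f\|+\|g\|\le C\varepsilon_n$.

Define
\[
y=-\sum_{|k|\le N_n}
\frac{\hat g_k(z)\,e^{2\pi ikx}}{e^{2\pi ik\alpha}-e^{-2\pi i\phi_n(z)}},
\qquad\mu=\frac y{b_n}.
\]
If $k$ is not resonant, the denominator is at least $c\rho_n$ on $\Delta''$. If
$k$ is resonant, it is at least $c|z-\zeta_k|$, while Cauchy's estimate gives
$|\hat g_k(z)|\le C\rho_n^{-1}|z-\zeta_k|\sup_{\Delta_n}|\hat g_k|$. Thus
\begin{equation}\label{incr}
\|\mu\|_{\Delta'',s_n}\le C\varepsilon_n/\rho_n\le\varepsilon_n^{9/10}.
\end{equation}
Put $m_{n+1}=m_n+\mu$ and $v_{n+1}=v_n+f$. Since
$b_n^+(\mu^+-\mu/m_n^2)=y^+-e^{-2\pi i\phi_n}y$, the new error is
\[
F_{n+1}=\Big(\frac1{m_n+\mu}-\frac1{m_n}+\frac\mu{m_n^2}\Big)
+\frac1{b_n^+}\sum_{|k|>N_n}\hat g_ke^{2\pi ikx}.
\]
Its norm for $(\Delta'',s_{n+1})$ is at most
$C\varepsilon_n^{9/5}+C\varepsilon_ne^{-\pi2^{-n}N_n}\le\varepsilon_{n+1}$.

By (\ref{incr}), $\phi_{n+1}-\phi_n=O(\varepsilon_n^{9/10})$ on $\Delta''$. So
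there is $z_{n+1}=z_n+O(\varepsilon_n^{9/10})$ with
$\phi_{n+1}(z_{n+1})=\theta$. The disk $\Delta_{n+1}$ lies in $\Delta''$, at
distance at least $\rho_n/8$ from its boundary. On $\Delta_{n+1}$, Cauchy's
estimate and (\ref{dc}) give
\[
|\phi_{n+1}'-\phi_n'|\le C\varepsilon_n^{9/10}/\rho_n,\qquad
\|\log b_{n+1}-\log b_n\|_{\Delta_{n+1},s_{n+1}}\le C4^n\varepsilon_n^{9/10}.
\]
These increments, and those in (\ref{incr}), have small sums if $\varepsilon_0$ is
small. So (\ref{ind}) holds at every step.

In the limit we obtain a real analytic potential $v$ of size $O(\varepsilon_0)$ on
$\T_1$. It is not constant, since $\hat v_1=\lambda$. For each $j$ we also obtain a
disk $\Delta_\infty$ of radius $r_j$, and an exact solution $m$ of (\ref{ric}) on
$\Delta_\infty\times\T_1$ with frequency $\alpha_j$. It satisfies
$m^2=e^{2\pi i\phi}b^+/b$, where $b$ and $1/b$ are bounded, and $\phi$ is
univalent and equals $\theta_j$ at the center of the disk.

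Whenever $\phi(z)$ is real, the recursion $u_n=m(z,n\alpha_j)u_{n-1}$ defines a
non-zero bounded solution of $H_{v,\alpha_j,0}u=Eu$. Hence
$2\cos\pi z\in\Sigma_{v,\alpha_j}$. The set of such $z$ contains an arc, so
$\Sigma_{v,\alpha_j}$ contains an interval. Thus $\alpha_j\in X(v)$ for every $j$.
\qed

\end{document}
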